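\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\cm}{\mathcal M}
\newcommand{\tu}{\tilde u}
\newcommand{\bu}{\bar u}

\begin{document}
\title{\bf Classification of the positive solitary waves of attractive coupled Schr\"odinger systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify all solutions $(\la,u)\in\R^k\times H^1(\R^3,\R^k)$ of
\[
 -\De u_i+\la_iu_i=\sum_{j=1}^k\be_{ij}u_j^2u_i,\qquad u_i>0\quad\text{in }\R^3,\qquad i=1,\dots,k,
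\]
for any number of components and arbitrary couplings $\be_{ij}=\be_{ji}>0$. In general neither the frequencies nor the masses determine a solution. We prove that the peak heights do: for every $\al\in(0,\infty)^k$ there is, up to translation, exactly one solution $(\la,u)$ with $\max u_i=\al_i$, and it depends analytically on $\al$. For $k=1$ this is the theorem of Coffman and Kwong. Uniqueness comes from a new monotonicity formula, which holds in dimensions $N\le3$ for every sum of attractive power-type interactions, also with radial traps. For two components the positive solutions form, modulo scaling and translation, a single analytic curve. In particular the admissible frequency ratios and the admissible mass ratios are intervals. For any number of components we obtain normalized solutions for all masses under explicit conditions on the couplings.

\medskip
\noindent{\it Key words:} Schr\"odinger system; attractive interaction; solitary wave; uniqueness; monotonicity formula; normalized solution.
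\end{abstract}

\section{Introduction}

Mixtures of $k$ Bose--Einstein condensates, as well as incoherently interacting light beams, are described by the equations
\begin{equation}\label{eq:NLS}
 -\mathrm i\,\pa_t\Phi_i=\De\Phi_i+\sum_{j=1}^k\be_{ij}|\Phi_j|^2\Phi_i,\qquad (x,t)\in\R^3\times\R,\quad i=1,\dots,k;
\end{equation}
see \cite{AA,Esry}. We are interested in attractive forces, $\be_{ij}=\be_{ji}>0$, and we write $\mu_i=\be_{ii}$. The flow preserves the mass $\int|\Phi_i|^2$ of each component. A solitary wave $\Phi_i=e^{\mathrm i\la_it}u_i(x)$ corresponds to a solution of
\begin{equation}\label{eq:cubic}
 -\De u_i+\la_iu_i=\sum_{j=1}^k\be_{ij}u_j^2u_i\quad\text{in }\R^3,\qquad i=1,\dots,k.
\end{equation}
For $k=1$ the positive solution is unique up to scaling and translation, by the work of Coffman \cite{Coffman} and Kwong \cite{Kwong}. For $k\ge2$ positive solutions have been studied from two points of view.

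In the first, the frequencies $\la_i$ are given. Existence results go back to \cite{AC,BWW,Sirakov}, among others, and finding the exact range of existence is known as Sirakov's problem \cite{WZZ}. For $k=2$ and $\la_1=\la_2$ the uniqueness conjecture of \cite{Sirakov} was proved for strong coupling by Wei and Yao \cite{WY}. The weak coupling case was settled recently by Chen, Liu, Wei and Yang \cite{CLWY}, after partial results in \cite{CZ,Ikoma,WY}. For unequal frequencies, uniqueness has been obtained in perturbative regimes \cite{BZZ,Ikoma,WY}. There are also recent classifications for two other systems: the integrable cubic system on the line \cite{GLW}, and the two-component quadratic system without self-interaction \cite{CW}.

In the second, the $\la_i$ are unknown and one prescribes
\begin{equation}\label{eq:norm}
 \int_{\R^3}u_i^2=a_i^2,\qquad i=1,\dots,k.
\end{equation}
Bartsch, Jeanjean and Soave \cite{BJS} found such normalized solutions by minimax methods, for couplings in ranges that depend on the masses. Other exponents are treated in \cite{BJ,GJ,JZZ}. For $k=2$, Bartsch, Zhong and Zou \cite{BZZ} removed the dependence on the masses by following the mass ratio along global continua of positive solutions. Their work shows that both problems are questions about one object, the set of all positive solutions $(\la,u)$. Degree theory provides large connected subsets of this set. It cannot tell whether they branch, or whether there are further solutions elsewhere.

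In this paper we determine the whole set, for every $k$ and all positive couplings. The peak heights $u_1(0),\dots,u_k(0)$ are global coordinates on it. This is not the uniqueness theorem for the radial initial value problem, because the frequencies are not given. The assertion is that exactly one $\la\in\R^k$ makes the solution of that problem positive and decaying. The proof compares the radial energies of two solutions with the energy of their geometric mean. It uses no homogeneity, no information on the Morse index and no counting of zeros, and so it applies to a large class of nonlinearities.

Section~\ref{sec:results} contains the statements and a comparison with earlier work. In Section~\ref{sec:prelim} we prove a decay estimate and a compactness lemma. The main idea is in Section~\ref{sec:mono}, where we establish the monotonicity formula and uniqueness. Existence and smooth dependence are proved in Section~\ref{sec:global}. The results on prescribed frequencies and prescribed masses are proved in Section~\ref{sec:proofs}.

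\section{Statement of results}\label{sec:results}

We write $\R_+=(0,\infty)$ and $|\cdot|_p$ for the $L^p$-norm, and we regard radial functions as functions of $r=|x|$. A \emph{positive solution} is a pair $(\la,u)$, where $\la\in\R^k$ and $u$ is a classical solution all of whose components are positive and tend to $0$ at infinity. For \eqref{eq:cubic} these are exactly the $H^1$-solutions with positive components. We call a positive solution \emph{decreasing} if all $u_i$ are radial and nonincreasing in $r$.

\begin{theorem}\label{thm:main}
Let $k\ge1$ and $\be_{ij}=\be_{ji}>0$.
\begin{itemize}
\item[\rm a)] For every $\al\in\R_+^k$ the system \eqref{eq:cubic} has exactly one decreasing solution $(\la^\al,u^\al)$ with $u^\al(0)=\al$.
\item[\rm b)] Every positive solution of \eqref{eq:cubic} is a translate of one of these.
\item[\rm c)] $(\la^\al,u^\al)\in\R_+^k\times H^2_{rad}(\R^3,\R^k)$ is a real analytic function of $\al$ and of the $\be_{ij}$.
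\end{itemize}
Thus the positive radial solutions form a connected analytic manifold, which the map $(\la,u)\mapsto u(0)$ identifies with $\R_+^k$.
\end{theorem}

This is a special case of two theorems on the system
\begin{equation}\label{eq:general}
 -\De u_i+\big(\la_i+W_i(|x|)\big)u_i=\pa_iF(u)\quad\text{in }\R^N,\qquad i=1,\dots,k.
\end{equation}
We set $G_i(u)=\pa_iF(u)/u_i$. Products and square roots of vectors are taken componentwise. The hypothesis for uniqueness is that the $G_i$ are convex in the variables $\log u_j$:
\begin{itemize}
\item[(F)] $F\in C^1(\R_+^k)$, $F(u)\to0$ as $u\to0$, and $2G_i(\sqrt{u\tu})\le G_i(u)+G_i(\tu)$ for all $u,\tu\in\R_+^k$ and all $i$.
\end{itemize}

\begin{theorem}\label{thm:unique}
Let $N\le3$, assume {\rm(F)}, and let the $W_i\in C^1([0,\infty))$ be nonnegative and nondecreasing. Let $(\la,u)$ and $(\tilde\la,\tu)$ be decreasing solutions of \eqref{eq:general} with $\int_{\R^N}W_i(u_i^2+\tu_i^2)<\infty$ for all $i$. If $u(0)=\tu(0)$, then $\la=\tilde\la$ and $u=\tu$.
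\end{theorem}

By the inequality between the arithmetic and the geometric mean, (F) holds for every function
\begin{equation}\label{eq:powers}
 F(u)=\sum_{\ga\in\Gamma}c_\ga u^\ga,\qquad u^\ga=u_1^{\ga_1}\cdots u_k^{\ga_k},\quad c_\ga\ge0,
\end{equation}
where $\Gamma\subset[0,\infty)^k\setminus\{0\}$ is finite. No growth restriction is needed. This covers the attractive power-type systems of \cite{BJ,GJ,JZZ} in dimensions $N\le 3$, as well as linear, quadratic and three-wave couplings. For existence we assume more:
\begin{itemize}
\item[(P)] $N\in\{2,3\}$, $W_i=0$, and $F$ has the form \eqref{eq:powers}. Each $\ga\in\Gamma$ has entries in $\{0\}\cup[2,\infty)$ whose sum exceeds $2$. For each $i$, one of the terms of $F$ is $\frac{\mu_i}{q_i}u_i^{q_i}$ with $\mu_i>0$, where $q_i\le4$ if $N=3$.
\end{itemize}

\begin{theorem}\label{thm:exist}
Assume {\rm(P)}. For every $\al\in\R_+^k$ there is exactly one decreasing solution of \eqref{eq:general} with $u(0)=\al$. As an element of $\R_+^k\times H^2_{rad}(\R^N,\R^k)$ it is a $C^1$-function of $\al$ and of the $c_\ga$, analytic if all exponents are even integers. If the system does not split into independent subsystems, then every positive solution is a translate of a decreasing one.
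\end{theorem}

\begin{remark}
a) For $k=1$ and a pure power, any two ground states can be rescaled to have the same height. So Theorem~\ref{thm:unique} gives a new proof of Kwong's theorem for $N\le3$. For a sum of two powers in $\R^3$, uniqueness at fixed frequency can fail, as D\'avila, del Pino and Guerra \cite{DPG} have shown. Under (P) the positive radial solutions nevertheless lie on one curve, parametrized by $u(0)$.

b) For $\De u+\la f(u)=0$ in a ball, it is classical that $u(0)$ is a global parameter; see \cite{Korman}. The reason there is that $\la$ can be scaled out, which is not possible in \eqref{eq:general}. For the scalar Schr\"odinger--Newton--Hooke equation the central value is known to determine the frequency of the ground state \cite{Ficek}.
\end{remark}

We now return to \eqref{eq:cubic} with $k=2$, and write $(u,v)=(u_1,u_2)$, $\be=\be_{12}$ and $(a,b)=(a_1,a_2)$. Let $(\la_1(s),\la_2(s),u_s,v_s)$ be the solution with peak heights $(s,1)$, and set
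\[
 \Lambda(s)=\frac{\la_1(s)}{\la_2(s)},\qquad \rho(s)=\frac{|u_s|_2}{|v_s|_2},\qquad s>0 .
\]
These functions are analytic. Let $U$ be the positive radial solution of $-\De U+U=U^3$ in $\R^3$, and put
\[
 \ell(\kappa)=-\inf\sigma(-\De-\kappa U^2),\qquad
 \tau_0=\inf_{\varphi\in H^1(\R^3)\setminus\{0\}}\frac{\int|\nabla\varphi|^2}{\int U^2\varphi^2}.
\]
Then $\ell\ge0$, and $\ell(\kappa)>0$ if and only if $\kappa>\tau_0$. The constant $\tau_0$ is the one introduced in \cite{BZZ}. Solutions are counted up to translation.

\begin{theorem}\label{thm:two}
Let $k=2$, $0<\mu_2\le\mu_1$ and $\be>0$.
\begin{itemize}
\item[\rm a)] The positive solutions of \eqref{eq:cubic} with given $\la_1,\la_2>0$ correspond bijectively to the roots of $\Lambda(s)=\la_1/\la_2$. The positive solutions of \eqref{eq:cubic}--\eqref{eq:norm} correspond bijectively to the roots of $\rho(s)=a/b$. Hence in both problems the ratios for which a solution exists form an interval, possibly reduced to a point.
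\item[\rm b)] $\Lambda(s)\to\ell(\be/\mu_2)$ as $s\to0$, and $\Lambda(s)\to1/\ell(\be/\mu_1)\in(0,\infty]$ as $s\to\infty$. If $\la_1/\la_2$ differs from these two limits, there are at most finitely many positive solutions.
\item[\rm c)] If $\be\notin\{\tau_0\mu_1,\tau_0\mu_2\}$, then for all $a,b>0$ there are at most finitely many positive solutions of \eqref{eq:cubic}--\eqref{eq:norm}. If $\tau_0\mu_2<\be<\tau_0\mu_1$, there is $\rho^*>0$ such that this problem has at least two positive solutions for $a/b<\rho^*$, at least one for $a/b=\rho^*$, and none for $a/b>\rho^*$.
\end{itemize}
\end{theorem}

\begin{remark}
a) In \cite[Section 4]{BZZ} three continua of positive solutions with $\la_2=1$ are constructed. Two bifurcate from the semitrivial solutions and one starts at $\be=0$. By Theorem~\ref{thm:main} the set of all positive radial solutions with $\la_2=1$ is a single analytic surface with coordinates $(\be,s)\in\R_+^2$. There are no secondary bifurcations and no further components.

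b) For $\tau_0\mu_2<\be<\tau_0\mu_1$, existence for small $a/b$ is due to \cite[Theorem 2.1]{BZZ}. Nonexistence for large $a/b$ is proved in \cite[Proposition 2.2]{BZZ} when $\be\ge\mu_2$. Connectedness closes the gap between these two statements.

c) By part c) of the theorem, the masses cannot replace the peak heights in Theorem~\ref{thm:main}. Nor can the frequencies. Indeed, for any $\mu_1,\mu_2$ there is a $\be$ with $\ell(\be/\mu_1)\ell(\be/\mu_2)=1$, and then $\Lambda$ is not injective by part b). We do not determine the exact number of roots in part a), nor the endpoints of the intervals in general.
\end{remark}

For any $k$, Theorem~\ref{thm:main} turns \eqref{eq:cubic}--\eqref{eq:norm} into $k$ equations for $k$ real unknowns. This gives existence for all masses.

\begin{theorem}\label{thm:many}
Let $k\ge2$ and $\be_{ij}=\be_{ji}>0$, and assume one of the following conditions:
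\begin{itemize}
\item[\rm(i)] $3\be_{jl}\le2(\be_{ij}+\be_{il})$ for all $i$ and all $j,l\ne i$, including $j=l$;
\item[\rm(ii)] $\sum_{j\ne i}\be_{ij}/\mu_j<\frac1{24}$ for all $i$.
\end{itemize}
Then \eqref{eq:cubic}--\eqref{eq:norm} has a positive solution for all $a_1,\dots,a_k>0$.
\end{theorem}

If $\be_{ij}=\be$ for all $i\ne j$, then (i) reads $\be\ge\frac34\max_i\mu_i$, whatever the number of components. The results of \cite{BJS} for $k\ge3$ require conditions that involve the masses. We do not claim that the constants are optimal; for $k=2$ those of \cite{BZZ} are better.

\section{Some preliminaries}\label{sec:prelim}

In this section we assume (P). We extend $F$ to $\R^k$ as an even function of each variable. Then $F\in C^2(\R^k)$ and $D^2F(0)=0$. The $G_i$ are continuous on $\R^k$, vanish at $0$, and are nondecreasing in each $|u_j|$. For a positive solution we put $Q_i=G_i(u)-\la_i$, so that $\De u_i+Q_iu_i=0$. If $u$ is radial, then $p_i=-u_i'/u_i$ satisfies
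\begin{equation}\label{eq:riccati}
 p_i'+\frac{N-1}{r}p_i=p_i^2+Q_i .
\end{equation}
Radial solutions also satisfy the Volterra equation
\begin{equation}\label{eq:volterra}
 u_i(r)=u_i(0)+\int_0^rt^{1-N}\int_0^ts^{N-1}\big(\la_iu_i-\pa_iF(u)\big)\,ds\,dt .
\end{equation}
The double integral defines a bounded operator from $C([0,R])$ to $C^2([0,R])$.

We use two known results.
\begin{itemize}
\item The inequality $-\De z\ge z^p$ has no positive solution in $\R^N$ if $p>1$ and $(N-2)p\le N$; see \cite[Theorem 8.4]{QS}.
\item Let $\De u_i+f_i(u)=0$ in $\R^N$, $N\ge2$, be a cooperative and fully coupled system with $f\in C^1$, and let the principal minors of $-Df$ be positive near $u=0$. Then the components of any positive solution tending to $0$ are radial about a common point and strictly decreasing; see \cite[Theorem 2]{BS}.
\end{itemize}

\begin{lemma}\label{lem:basic}
Let $(\la,u)$ be a positive solution.
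\begin{itemize}
\item[\rm a)] All $\la_i$ are positive, and $u$ and $\nabla u$ decay exponentially. If the system does not split, then $u$ is a translate of a decreasing solution.
\item[\rm b)] If the solution is decreasing, then $\la_i<G_i(u(0))$, $u_i''(0)<0$, $u_i'<0$ for $r>0$, $p_i$ is bounded, and
\begin{equation}\label{eq:decay}
 \mu_i\,r^2u_i(r)^{q_i-2}\le\frac{2Nq_i}{(q_i-2)^2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
a) If $\la_i\le0$, then $-\De u_i\ge\mu_iu_i^{q_i-1}$, which the first result above excludes. So $Q_i\to-\la_i<0$ at infinity, and the decay follows from the comparison principle and gradient estimates. Since $\pa_i\pa_jF\ge0$ on $\R_+^k$ and $D^2F(0)=0$, the second result gives the symmetry.

b) We drop the index $i$. The function $Q$ is nonincreasing. If $Q(0)\le0$, then $u$ would be subharmonic, which is impossible. So $Q(0)>0$ and $Nu''(0)=-Q(0)u(0)<0$. As $Q$ is bounded, a solution of \eqref{eq:riccati} that is large at some $r\ge1$ blows up at a finite radius. Hence $p$ is bounded.

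The function $e=u'^2+Qu^2$ tends to $0$ at infinity. Every term of $G$ is nonincreasing in $r$, so
\[
 e'=Q'u^2-\frac{2(N-1)}ru'^2\le\mu(q-2)u^{q-1}u'.
\]
Thus $e\ge\mu\frac{q-2}qu^q$. By \eqref{eq:riccati},
\[
 (r^{N-1}p)'=r^{N-1}\frac e{u^2}\ge\mu\frac{q-2}q\,r^{N-1}u^{q-2}.
\]
Since $u$ is nonincreasing, integration gives $p\ge\mu\frac{q-2}{Nq}\,r\,u^{q-2}>0$. This means $(u^{2-q})'\ge\mu\frac{(q-2)^2}{Nq}\,r$, and \eqref{eq:decay} follows by one more integration.
\end{proof}

In the next lemma the exponents are fixed. The coefficients $c_\ga$ may depend on $n$, provided that they converge to coefficients satisfying (P).

\begin{lemma}\label{lem:compact}
Let $(\la^n,u^n)$ be decreasing solutions with $u^n(0)\to\al\in[0,\infty)^k\setminus\{0\}$, and let $I=\{i:\al_i>0\}$. Along a subsequence, $\la^n\to\la$ and $u^n\to u$ uniformly on $\R^N$, and the following holds.
\begin{itemize}
\item[\rm a)] $u_i=0$ for $i\notin I$, and $(\la_i,u_i)_{i\in I}$ is a decreasing solution of the subsystem with indices in $I$. In particular $\la_i>0$ for $i\in I$.
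\item[\rm b)] $\la_i=-\inf\sigma\big(-\De-G_i(u)\big)$ for every $i$.
\item[\rm c)] If $\la_i>0$, then $u_i^n\to u_i$ in $L^2(\R^N)$.
\end{itemize}
\end{lemma}

\begin{proof}
The $u^n$ are uniformly bounded, and the $\la^n$ are bounded by Lemma~\ref{lem:basic}. By \eqref{eq:volterra} a subsequence converges in $C^2_{loc}$. By \eqref{eq:decay} the convergence is uniform and $u$ tends to $0$ at infinity. Now a) follows from the strong maximum principle and Lemma~\ref{lem:basic}, since the subsystem again satisfies (P).

The function $u_i^n$ is a positive eigenfunction, so b) holds for each $n$. It passes to the limit because the potentials converge uniformly.

If $\la_i>0$, then $Q_i^n\le-\la_i/2$ outside a fixed ball for large $n$. Hence $u_i^n$ decays exponentially, uniformly in $n$, and c) follows.
\end{proof}

\section{A monotonicity formula}\label{sec:mono}

Here we only assume (F) and the conditions on $W_i$ from Theorem~\ref{thm:unique}. For $\la\in\R^k$ and a radial function $z$ with values in $\R_+^k$, the radial energy is
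\[
 H_\la[z]=|z'|^2-\sum_i(\la_i+W_i)z_i^2+2F(z).
\]
Let $(\la,u)$ and $(\tilde\la,\tu)$ be radial solutions of \eqref{eq:general} with positive components, on some interval of radii. We set
\[
 \bu=\sqrt{u\tu},\qquad \bar\la=\tfrac12(\la+\tilde\la),\qquad
 w_i=\log\frac{\tu_i}{u_i},\qquad \theta_i=-\frac{r\bu_i'}{\bu_i},
\]
and define
\begin{equation}\label{eq:M}
 \cm(r)=H_\la[u]+H_{\tilde\la}[\tu]-2H_{\bar\la}[\bu]+\frac{N-1}{r^2}\,|u-\tu|^2 .
\end{equation}

Comparing Pohozaev functions of two solutions is a well-known route to uniqueness \cite{SW}, and it is adapted to systems in \cite{CLWY}. There the frequencies agree and the central values differ; here it is the other way round. Convexity along a mean of two solutions is familiar from sublinear problems, cf.\ \cite{BO}, but that argument does not apply to focusing nonlinearities.

\begin{proposition}\label{prop:mono}
Let $D_i=G_i(u)+G_i(\tu)-2G_i(\bu)$. Then
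\begin{equation}\label{eq:mono}
\begin{aligned}
 -\cm'={}&\sum_i\Big(W_i'\,(u_i-\tu_i)^2+\frac{2\theta_i\bu_i^2}{r}D_i\Big)\\
 &+\sum_i\frac{\bu_i^2}{r^3}\Big(\frac{3-N}2\,\theta_i(rw_i')^2+\frac{N-1}2\,E(\theta_i,w_i,rw_i')\Big),
\end{aligned}
\end{equation}
where, with $c=\cosh w-1$ and $S=\sinh w$,
\[
 E(\theta,w,d)=(\theta+2+2c)d^2-4(2\theta+1)Sd+8(\theta^2+\theta+1)c .
\]
For $\theta\ge0$ we have $E\ge0$, and $E>0$ unless $w=0$. In particular, if $N\le3$ and the $\bu_i$ are nonincreasing, then $\cm$ is nonincreasing.
\end{proposition}

\begin{proof}
For every positive radial $C^2$-function $z$,
\begin{equation}\label{eq:H'}
 H_\la[z]'=-\frac{2(N-1)}r|z'|^2-\sum_iW_i'z_i^2+\sum_i(z_i^2)'\Big(\frac{\De z_i}{z_i}-\la_i-W_i+G_i(z)\Big).
\end{equation}
The last bracket vanishes for $(\la,u)$ and for $(\tilde\la,\tu)$. From $\De z_i/z_i=\De\log z_i+|\nabla\log z_i|^2$ we obtain
\[
 \frac{\De\bu_i}{\bu_i}=\frac12\Big(\frac{\De u_i}{u_i}+\frac{\De\tu_i}{\tu_i}\Big)-\frac14w_i'^2 .
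\]
So for $(\bar\la,\bu)$ the bracket in \eqref{eq:H'} equals $-\frac12D_i-\frac14w_i'^2$. Since $(\bu_i^2)'=-2\theta_i\bu_i^2/r$, we find
\begin{equation}\label{eq:M'}
\begin{aligned}
 -\cm'=\sum_i\Big\{&W_i'(u_i-\tu_i)^2+\frac{2\theta_i\bu_i^2}r\Big(D_i+\frac12w_i'^2\Big)\\
 &+(N-1)\Big[\frac2r\big(u_i'^2+\tu_i'^2-2\bu_i'^2\big)-\Big(\frac{(u_i-\tu_i)^2}{r^2}\Big)'\Big]\Big\}.
\end{aligned}
\end{equation}
We drop the index and put $d=rw'$. From $u=\bu e^{-w/2}$ and $\tu=\bu e^{w/2}$ we get
\[
 ru'=-\bu e^{-w/2}\big(\theta+\tfrac d2\big),\qquad r\tu'=-\bu e^{w/2}\big(\theta-\tfrac d2\big),\qquad (u-\tu)^2=2\bu^2c .
\]
Consequently
\begin{align}
 r^2\big(u'^2+\tu'^2-2\bu'^2\big)&=\bu^2\Big(\tfrac12(1+c)d^2-2\theta Sd+2\theta^2c\Big),\label{eq:kin}\\
 r^3\Big(\frac{(u-\tu)^2}{r^2}\Big)'&=\bu^2\big(2Sd-4(\theta+1)c\big).\notag
\end{align}
The square bracket in \eqref{eq:M'} therefore equals
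\[
 \frac{\bu^2}{r^3}\Big((1+c)d^2-2(2\theta+1)Sd+4(\theta^2+\theta+1)c\Big)=\frac{\bu^2}{r^3}\cdot\frac{E-\theta d^2}2 .
\]
The term containing $w'^2$ in \eqref{eq:M'} is $\bu^2r^{-3}\theta d^2$. This proves \eqref{eq:mono}.

Finally we complete the square. Using $S^2=c^2+2c$ and
\[
 (\theta+2)(\theta^2+\theta+1)-(2\theta+1)^2=(\theta-1)^2(\theta+1),
\]
we obtain
\[
 (\theta+2+2c)\,E=\big((\theta+2+2c)d-2(2\theta+1)S\big)^2+8(\theta-1)^2(\theta+1)\,c+12c^2 .
\]
This gives the assertions about $E$. The last statement follows because $D_i\ge0$ by (F).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By Proposition~\ref{prop:mono}, $\cm$ is nonincreasing on $(0,\infty)$. At $r=0$ the functions $u$, $\tu$ and $\bu$ coincide and their derivatives vanish. Hence $u-\tu=O(r^2)$, and since $\la+\tilde\la=2\bar\la$ we get $\cm(r)\to0$ as $r\to0$.

As $r\to\infty$, the functions $u$, $\tu$ and $\bu$ tend to $0$, so
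\[
 \cm\ge-2|\bu'|^2-\sum_iW_i(u_i-\tu_i)^2+o(1).
\]
The $\bu_i$ are monotone and bounded. Therefore $|\bu'|+\sum_iW_i(u_i-\tu_i)^2$ is integrable on $(1,\infty)$ and tends to $0$ along a sequence of radii going to infinity. Thus $\limsup_{r\to\infty}\cm\ge0$.

It follows that $\cm\equiv0$, and every term in \eqref{eq:mono} vanishes. If $N\ge2$, then $E=0$ gives $w_i\equiv0$. If $N=1$, then $\theta_iw_i'^2\equiv0$. Where $\theta_i=0$ we have $u_i'=\tu_i'=0$, so $w_i'=0$ there too, and again $w_i\equiv0$. Hence $u=\tu$, and the equations give $\la=\tilde\la$.
\end{proof}

\begin{remark}
Dimension three is the limit of this argument. For $\theta=1$ and $d=2w$ we have $E=O(w^4)$, so the last bracket in \eqref{eq:mono} takes negative values when $N>3$. We do not know whether Theorem~\ref{thm:unique} holds for $N\ge4$.
\end{remark}

\section{The global manifold of solutions}\label{sec:global}

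We assume (P) again. The next lemma is the infinitesimal version of Theorem~\ref{thm:unique}.

\begin{lemma}\label{lem:linear}
Let $(\la,u)$ be a decreasing solution. Suppose that $(\nu,\phi)\in\R^k\times H^2_{rad}(\R^N,\R^k)$ satisfies
\[
 -\De\phi_i+\la_i\phi_i+\nu_iu_i=\sum_j\pa_i\pa_jF(u)\,\phi_j,\qquad\phi_i(0)=0,\qquad i=1,\dots,k .
\]
Then $\nu=0$ and $\phi=0$.
\end{lemma}

\begin{proof}
The function $\phi$ is smooth. Put $\om_i=\phi_i/u_i$ and $\theta_i=rp_i$, and fix $R>0$. Let $u^\eps$ solve \eqref{eq:volterra} with frequencies $\la+\eps\nu$ and with $u^\eps(0)=u(0)$. Since $F$ is smooth on $\R_+^k$, for small $\eps$ this solution exists and is positive on $[0,R]$, and it depends smoothly on $\eps$. Its derivative at $\eps=0$ solves the same linear Volterra equation as $\phi$. Hence
\[
 u^\eps=u+\eps\phi+o(\eps)\quad\text{in }C^2([0,R]).
\]
By Lemma~\ref{lem:basic}~b), the components of $u^\eps$ are decreasing on $[0,R]$ for small $\eps$.

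Let $\cm_\eps$ be the function \eqref{eq:M} for the pair $(\la,u)$, $(\la+\eps\nu,u^\eps)$. It vanishes at $r=0$. By \eqref{eq:kin} and \eqref{eq:powers}, $\eps^{-2}\cm_\eps$ converges pointwise to
\[
 \mathcal L=\sum_i\Big(\phi_i'^2-\frac12u_i^2\om_i'^2+\Big(\frac{N-1}{r^2}-\la_i\Big)\phi_i^2-\nu_iu_i\phi_i\Big)
 +\frac12\sum_{\ga\in\Gamma}c_\ga u^\ga(\ga\cdot\om)^2 .
\]
The quadratic part of $E$ in $(w,d)$ is $(\theta+1)(d-2w)^2+(d-2\theta w)^2$. We integrate \eqref{eq:mono} over $(0,R)$, keep only the terms with $E$, divide by $\eps^2$ and apply Fatou's lemma. This yields, for every $R>0$,
\begin{equation}\label{eq:lin}
 \frac{N-1}2\sum_i\int_0^R\frac{u_i^2}{r^3}\Big((\theta_i+1)(r\om_i'-2\om_i)^2+(r\om_i'-2\theta_i\om_i)^2\Big)dr\le-\mathcal L(R).
\end{equation}

Now $u_i\om_i'=\phi_i'+p_i\phi_i$ with $p_i$ bounded. Also $u^\ga\om_j^2\le C\phi_j^2$ whenever $\ga_j\ne0$, because then $\ga_j\ge2$. So $|\mathcal L|\le C(|\phi'|^2+|\phi|^2+|u|^2)$ for $r\ge1$, and $\mathcal L$ is integrable on $(1,\infty)$. We let $R\to\infty$ along a sequence with $\mathcal L(R)\to0$ and conclude that the integrands in \eqref{eq:lin} vanish. Thus $\om_i=C_ir^2$ and $(1-\theta_i)\om_i=0$. Since $\theta_i(0)=0$, we get $C_i=0$. Hence $\phi=0$, and then $\nu=0$.
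\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:exist} and \ref{thm:main}]
Uniqueness follows from Theorem~\ref{thm:unique}, and symmetry from Lemma~\ref{lem:basic}~a). It remains to prove existence and regularity.

Fix the exponents. Let $\mathcal P$ be the convex set of all $(\al,c)$ such that $\al\in\R_+^k$ and the coefficients $c=(c_\ga)$ satisfy (P). Let $\mathcal P_0\subset\mathcal P$ consist of those $(\al,c)$ for which a decreasing solution with $u(0)=\al$ exists. This set is closed in $\mathcal P$ by Lemma~\ref{lem:compact}~a). It is not empty, because the uncoupled equations $-\De u_i+u_i=u_i^{q_i-1}$ have decreasing solutions \cite{BL}.

To see that $\mathcal P_0$ is open in $\mathcal P$, consider the map
\begin{gather*}
 T_c:\R^k\times H^2_{rad}(\R^N,\R^k)\to L^2_{rad}(\R^N,\R^k)\times\R^k,\\
 T_c(\la,u)=\Big(\big(-\De u_i+\la_iu_i-\pa_iF(u)\big)_i,\ u(0)\Big).
\end{gather*}
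Since $H^2$ embeds into the bounded continuous functions, it is of class $C^1$ in $(c,\la,u)$. It is polynomial if the exponents are even integers. At a decreasing solution we have $\la_i>0$, and $D^2F(u(x))\to0$ as $|x|\to\infty$. So the derivative of $T_c$ is a compact perturbation of the isomorphism $(\nu,\phi)\mapsto\big((-\De\phi_i+\la_i\phi_i)_i,\nu\big)$. It is injective by Lemma~\ref{lem:linear}, hence invertible. For $(\hat\al,\hat c)$ near $(\al,c)$, the implicit function theorem gives solutions $(\hat\la,\hat u)$ of $T_{\hat c}(\hat\la,\hat u)=(0,\hat\al)$, with the regularity stated in the theorem.

We check that these are decreasing solutions. They are uniformly close to $u$. So there is a fixed $R$ such that $\De\hat u_i=h_i\hat u_i$ with $h_i>0$ for $r\ge R$. By \eqref{eq:volterra} they are close to $u$ in $C^2([0,R])$. Hence $\hat u_i>0$ and $\hat u_i'<0$ on $(0,R]$, by Lemma~\ref{lem:basic}~b). On $(R,\infty)$ the function $\hat u_i$ has neither a positive local maximum nor a negative local minimum, and it tends to $0$. Therefore it is nonnegative and nonincreasing there, and it is positive by the strong maximum principle.

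Thus $\mathcal P_0=\mathcal P$. By uniqueness the local solution maps fit together to a global one. This proves Theorem~\ref{thm:exist}. Theorem~\ref{thm:main} is the case $N=3$, $F(u)=\frac14\sum_{i,j}\be_{ij}u_i^2u_j^2$.
\end{proof}

\section{Proof of Theorems~\ref{thm:two} and \ref{thm:many}}\label{sec:proofs}

From now on we deal with \eqref{eq:cubic}. The scaling $u\mapsto tu(t\,\cdot)$ and uniqueness give
\begin{equation}\label{eq:scaling}
 \la^{t\al}=t^2\la^\al,\qquad |u_i^{t\al}|_2^2=t^{-1}|u_i^\al|_2^2\qquad\text{for }t>0 .
\end{equation}
Lemma~\ref{lem:compact} shows that a component with small peak has small mass if the other components bind it. The next lemma treats the opposite situation. Let $S_0$ be the Sobolev constant, so that $S_0|\varphi|_6^2\le|\nabla\varphi|_2^2$.

\begin{lemma}\label{lem:mass}
Let $(\la,u)$ be a decreasing solution such that $\sum_{j\ne i}\be_{ij}\int u_j^2u_i^2\le\delta|\nabla u_i|_2^2$ for some $i$ and some $\delta<1$. Then
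\[
 u_i(0)\,|u_i|_2^2\ge\big((1-\delta)S_0/\mu_i\big)^{3/2}.
\]
\end{lemma}

\begin{proof}
We test the $i$-th equation with $u_i$ and use $\la_i>0$:
\[
 (1-\delta)|\nabla u_i|_2^2\le\mu_i|u_i|_4^4\le\mu_i|u_i|_3^2|u_i|_6^2
 \le\frac{\mu_i}{S_0}\big(u_i(0)|u_i|_2^2\big)^{2/3}|\nabla u_i|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
a) By \eqref{eq:scaling}, on the ray $\{t(s,1):t>0\}$ the ratios $\la_1/\la_2$ and $|u|_2/|v|_2$ are equal to $\Lambda(s)$ and $\rho(s)$. Each of $\la_2$ and $|v|_2$ takes every positive value exactly once on this ray. So a) follows from Theorem~\ref{thm:main}.

b) Let $s\to0$. By Lemma~\ref{lem:compact} and uniqueness, $v_s$ converges uniformly and in $L^2$ to the scalar solution
\[
 v_0=\sqrt{\la_2/\mu_2}\;U\big(\sqrt{\la_2}\,\cdot\big),
\]
where $\la_2=\lim\la_2(s)$ is determined by $v_0(0)=1$. The same lemma gives
\[
 \la_1(s)\to-\inf\sigma(-\De-\be v_0^2)=\la_2\,\ell(\be/\mu_2).
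\]
For $s\to\infty$ we rescale to the peak heights $(1,1/s)$ and exchange the components. This proves the two limits. If $\la_1/\la_2$ differs from both, then the zeros of the analytic function $\Lambda-\la_1/\la_2$ lie in a compact subset of $\R_+$. So there are finitely many.

c) Let $s\to0$ again. If $\be>\tau_0\mu_2$, then $\lim\la_1(s)>0$, and $|u_s|_2\to0$ by Lemma~\ref{lem:compact}~c). If $\be<\tau_0\mu_2$, we use
\[
 \be\int v_s^2u_s^2\le\Big(\frac\be{\tau_0\mu_2}+\frac\be{S_0}\big|v_s^2-v_0^2\big|_{3/2}\Big)|\nabla u_s|_2^2 .
\]
Since $v_s\to v_0$ in $L^3$, Lemma~\ref{lem:mass} applies with a fixed $\delta<1$ and gives $|u_s|_2\to\infty$. Exchanging the components for $s\to\infty$, we arrive at
\[
 \lim_{s\to0}\rho(s)=\begin{cases}0,&\be>\tau_0\mu_2,\\ \infty,&\be<\tau_0\mu_2,\end{cases}
 \qquad
 \lim_{s\to\infty}\rho(s)=\begin{cases}\infty,&\be>\tau_0\mu_1,\\ 0,&\be<\tau_0\mu_1;\end{cases}
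\]
compare \cite[Sections 4 and 5]{BZZ}. Finiteness follows as in b). If $\tau_0\mu_2<\be<\tau_0\mu_1$, both limits are $0$, and the remaining claims hold with $\rho^*=\max\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
(i) Let $\Sigma=\{\al\in[0,\infty)^k:\sum_i\al_i=1\}$. For $\al\in\Sigma$ with support $I$, let $u^\al$ be the solution of the subsystem $I$ given by Theorem~\ref{thm:main}, completed by zero components. Put $m_i(\al)=|u_i^\al|_2^2$.

We claim that for $i\notin I$ the operator $-\De-V_i$ has negative spectrum, where $V_i=\sum_{j\in I}\be_{ij}u_j^2$ and $u=u^\al$. Let $\varphi=|u|$. The Pohozaev identity and (i) give
\begin{align*}
 \int|\nabla\varphi|^2&\le\sum_{j\in I}\int|\nabla u_j|^2=\frac34\sum_{j,l\in I}\be_{jl}\int u_j^2u_l^2\\
 &\le\frac12\sum_{j,l\in I}(\be_{ij}+\be_{il})\int u_j^2u_l^2=\int V_i\varphi^2 .
\end{align*}
If $-\De-V_i\ge0$, then $\varphi$ minimizes the quadratic form, so $-\De\varphi=V_i\varphi\ge0$. But a positive superharmonic function on $\R^3$ is bounded below by a multiple of $1/r$ at infinity, whereas $\varphi$ decays exponentially. This proves the claim.

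Next we show that $m$ is continuous on $\Sigma$. Let $\al^n\to\al$. Passing to a subsequence, we may assume that the $\al^n$ have a common support, and we apply Lemma~\ref{lem:compact} to that subsystem. The limit is $u^\al$ by uniqueness. All limit frequencies are positive, by parts a) and b) of the lemma and the claim. Part c) now gives $m(\al^n)\to m(\al)$.

Hence $f=m/\sum_im_i$ is a continuous map $\Sigma\to\Sigma$, and $f_i(\al)=0$ if and only if $\al_i=0$. The linear homotopy from $f$ to the identity maps the boundary of $\Sigma$ into itself. So $f$ has Brouwer degree $1$ at each interior point of $\Sigma$. Such a point therefore has a preimage, which lies in $\R_+^k$. Thus all mass ratios occur, and by \eqref{eq:scaling} all masses occur.

(ii) Multiply the $\be_{ij}$ with $i\ne j$ by $t\in[0,1]$. Let $m^t(\al)\in\R_+^k$ be the vector of masses of the decreasing solution with peak heights $\al\in\R_+^k$. It is continuous in $(t,\al)$ by Theorem~\ref{thm:exist}.

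Estimate \eqref{eq:decay} reads $u_j^2\le6/(\mu_jr^2)$. By Hardy's inequality,
\[
 \int u_j^2u_i^2\le\frac{24}{\mu_j}\,|\nabla u_i|_2^2 .
\]
So (ii) and Lemma~\ref{lem:mass} give a constant $c_0>0$ with $\al_im_i^t(\al)\ge c_0$ for all $i$, $t$ and $\al$.

There is also a constant $C_0$ with $\al_im_i^t(\al)\le C_0$ whenever $\al_i=\max_j\al_j$. Indeed, by \eqref{eq:scaling} we may assume $\al_i=1$. Then Lemma~\ref{lem:compact} shows that $m_i^t(\al)$ cannot tend to infinity along any sequence of such $(t,\al)$.

By these two bounds, the solutions of $m^t(\al)=(a_1^2,\dots,a_k^2)$, $0\le t\le1$, stay in a compact subset of $\R_+^k$. For $t=0$ we have
\[
 m_i^0(\al)=\frac{U(0)\,|U|_2^2}{\mu_i^{3/2}\,\al_i}.
\]
This is a diffeomorphism of $\R_+^k$ of degree $(-1)^k$. By homotopy invariance there is a solution for $t=1$.
\end{proof}

\end{document}
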